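\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\vip}{\vskip0.15cm}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\pr}[1]{\langle #1\rangle}

\newtheorem{theo}{\indent Theorem}
\newtheorem{prop}[theo]{\indent Proposition}
\newtheorem{lem}[theo]{\indent Lemma}
\newtheorem{defin}[theo]{\indent Definition}

\begin{document}

\title{Unconditional uniqueness for the Boltzmann equation
with cutoff and weakly soft potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the spatially homogeneous Boltzmann equation in dimension $3$,
with angular cutoff and with the singular velocity cross section $|v-v_*|^\gamma$,
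$\gamma<0$. For a class of angular cross sections and for $|\gamma|$ small enough
($\gamma\in[-1/8,0)$ when the scattering is isotropic), we show that every probability
measure is the initial condition of exactly one weak solution, and that the dependence on
the initial condition is H\"older continuous. No moment, entropy or integrability condition is
imposed, either on the data or on the solution. The problem is supercritical for each
$\gamma<0$, and the solutions need not satisfy the known uniqueness criteria.
The proof rests on a new monotone quantity, built from the traceless Hessian of the
solutions to the adjoint linearized equation.
\end{abstract}

\section{Introduction}

The velocity distribution $f_t(dv)$ of a spatially homogeneous gas in $\rr^3$ satisfies,
for every smooth test function $\vp$,
\begin{equation}\label{be}
\frac d{dt}\int\vp(v)f_t(dv)=\frac12\iint|v-v_*|^\gamma\,\cC\vp(v,v_*)\,f_t(dv)f_t(dv_*),
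\end{equation}
where
\begin{gather*}
\cC\vp(v,v_*)=\int_{S^2}b(\theta)\big[\vp(v')+\vp(v_*')-\vp(v)-\vp(v_*)\big]d\sigma,\\
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=v+v_*-v'.
\end{gather*}
Here $d\sigma$ is the uniform probability measure on the sphere, and $\theta$ is the angle
between $\sigma$ and $v-v_*$. We are concerned with soft potentials, $\gamma<0$, under
Grad's cutoff, $\int b\,d\sigma<\infty$. Our question is whether $f_0$ determines $f_t$.
The known results fall into three groups.

$\bullet$ For $\gamma=0$, the flow contracts the quadratic Wasserstein distance
(Tanaka \cite{t}), and finite energy is enough for uniqueness (Toscani-Villani \cite{tv}).
For $\gamma\in(0,1]$ with cutoff, the energy-conserving solution is unique
(Mischler-Wennberg \cite{mw}, and Lu-Mouhot \cite{lm} for measures).

$\bullet$ For $\gamma<0$, weak solutions exist (Villani \cite{v1}), but uniqueness requires
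more information. Desvillettes-Mouhot \cite{dm} assume some weighted Sobolev regularity.
Fournier-Gu\'erin \cite{fg} and Fournier-Mouhot \cite{fm} assume that
$f\in L^1([0,T],L^p)$ with $p>3/(3+\gamma)$, in order to have
\begin{equation}\label{crit}
\int_0^T\Lambda(f_t)dt<\infty,\qquad\hbox{where}\quad
\Lambda(f)=\sup_v\int|v-v_*|^\gamma f(dv_*).
\end{equation}

$\bullet$ Without cutoff, the smoothing effect of grazing collisions permits rougher data,
see Xu \cite{x} and Alonso-Gervais-Lods \cite{agl}. Dong-Guo-Ji \cite{dgj} reach the
critical Sobolev space up to a logarithm. Global solutions are obtained from the decay of the
Fisher information, due to Imbert-Silvestre-Villani \cite{isv}; see also Li \cite{li} for
smooth data with cutoff.

\vip
Fournier \cite{f} discovered, on a linearized two-dimensional model, that the singularity of
$|v-v_*|^\gamma$ can turn a singular measure into a function even with cutoff. One of his
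motivations was to bring solutions into a uniqueness class such as (\ref{crit}). With cutoff,
this cannot happen from the initial time: we check in Section \ref{res} that (\ref{crit}) fails
as soon as $\Lambda(f_0)=\infty$. To our knowledge, uniqueness with cutoff was not known for any
$\gamma<0$ for general data of finite energy and entropy.

\vip
We show that, for weakly soft potentials, no regularization is needed: uniqueness holds for
{\it all} probability measures. The result does not cover the whole range $\gamma\in(-2,0)$.

\vip
{\bf Formal argument.} A perturbation of $f_0$ is carried to time $T$ by the linearized
equation. By duality, it is enough to control the solutions of
$$
\partial_t\vp_t(v)+\int|v-v_*|^\gamma\cC\vp_t(v,v_*)f_t(dv_*)=0 .
$$
A direct estimate brings in $\Lambda(f_t)$. This is wasteful, since a concentrated group of
particles collides very often but keeps its mass, momentum and energy. One should thus use a
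seminorm that does not see the collision invariants $1$, $v$, $|v|^2$. These span the kernel of
the traceless Hessian $A_\vp=D^2\vp-\frac13(\Delta\vp)I$. We will prove that for a suitable $q>2$,
\begin{equation}\label{mono}
t\mapsto\int|A_{\vp_t}(v)|^qf_t(dv)\quad\hbox{is nondecreasing.}
\end{equation}
The derivative of (\ref{mono}) is an integral against $|v-v_*|^\gamma f_t(dv)f_t(dv_*)$, and the
integrand has a sign for each pair $(v,v_*)$. Hence the size of the collision frequency plays no
role. Strictly speaking, we establish (\ref{mono}) for regularized equations, and we then compare
an arbitrary weak solution to their solutions.

\vip
Several ideas are borrowed. The reduction of a monotonicity property to a two-particle inequality
follows Guillen-Silvestre \cite{gs} and \cite{isv}, and (\ref{mono}) is an estimate in the style of
Bakry-\'Emery \cite{be}. Distances defined by second derivatives of test functions go back to
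Zolotarev \cite{z}. Comparing a rough trajectory to a smooth flow through the linearized equation is
the strategy of Mischler-Mouhot \cite{mm} and Norris \cite{n} for Kac's particle system. We have not
found the functional (\ref{mono}) in the literature.

\vip
Section \ref{res} contains the precise statement and Section \ref{pro} the proof. The computations
on the sphere are gathered in an appendix.

\section{Main result}\label{res}

{\bf Assumption $(A1)$:} $b:(0,\pi)\to(0,\infty)$ satisfies $b(\pi-\theta)=b(\theta)$ and
$\int b\,d\sigma=1$.

{\bf Assumption $(A2)$:} on $(0,\pi/2]$, $b(\theta)$ is nonincreasing and
$b(\theta)\sin^4\theta$ is nondecreasing.

\vip
The symmetry and the normalization are harmless, because $\cC$ only depends on the symmetrized
cross section and time can be rescaled. The examples include the isotropic cross section
$b\equiv1$ and, up to a constant factor, $(\sin\theta)^{-k}$ with $k\in(0,2)$ and the truncated
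power laws $\min(N,(\sin\theta)^{-k})$ with $k\in[2,4]$.

We write $\pr{f,\vp}=\int\vp\,df$, and $C^2_b$ for the space of $C^2$ functions which are bounded
together with their first two derivatives. Matrices carry the Frobenius norm and the scalar product
$M:N$. We set $\cA\vp=|v-v_*|^\gamma\cC\vp$ if $v\ne v_*$ and $\cA\vp=0$ if $v=v_*$. By Taylor's formula,
$$
|\cC\vp(v,v_*)|\le4\min\big(\|\vp\|_\infty,|v-v_*|^2\|D^2\vp\|_\infty\big).
$$
So for $\gamma\in(-2,0)$ and $\vp\in C_b^2$, the function $\cA\vp$ is continuous and bounded by
$4\|\vp\|_{C^2_b}$. We put $\pr{Q(f),\vp}=\frac12\iint\cA\vp\,df\,df$.

\begin{defin}
Let $\gamma\in(-2,0)$. A weak solution is a measurable family $(f_t)_{t\ge0}$ of probability
measures on $\rr^3$ such that, for all $\vp\in C^2_b$ and $T\ge0$,
$$
\pr{f_T,\vp}=\pr{f_0,\vp}+\int_0^T\pr{Q(f_t),\vp}dt .
$$
\end{defin}

Let $\cW(f,g)$ be the infimum of $\mathbb E[\min(1,|V-V'|)]$ over all pairs $(V,V')$ with marginal laws
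$f$ and $g$. This distance metrizes the weak convergence. We denote by $W_2$ the quadratic Wasserstein
distance.

\begin{theo}\label{main}
Assume $(A1)$ and $(A2)$. There is $\gamma_0\in(0,1/8]$, depending only on $b$ and equal to $1/8$ when
$b\equiv1$, such that the following holds for all $\gamma\in[-\gamma_0,0)$.

(i) For every probability measure $f_0$ on $\rr^3$, there is exactly one weak solution starting from $f_0$.

(ii) For each $T\ge0$, there is $C_T$, depending only on $b$ and $T$, such that for any two weak solutions
$f,g$ and any $\psi\in C_b^2$,
$$
|\pr{f_T-g_T,\psi}|\le C_T\|\psi\|_{C_b^2}\,\cW(f_0,g_0)^{1/4}.
$$

(iii) If moreover $f_0$ and $g_0$ have mean $0$ and second moment $1$, and if
$m_6=\pr{f_0+g_0,|v|^6}$ is finite, then for a universal constant $C$,
$$
\sup_{T\ge0}|\pr{f_T-g_T,\psi}|\le C(1+m_6)\|D^2\psi\|_\infty\,W_2(f_0,g_0)^{1/4}.
$$
\end{theo}

Let us explain why this is out of reach of (\ref{crit}). Suppose that a weak solution satisfies
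$L=\int_0^T\Lambda(f_t)dt<\infty$, with the convention $0^\gamma=\infty$. For $\vp\ge0$, we have
$\frac d{dt}\pr{f_t,\vp}\ge-\Lambda(f_t)\pr{f_t,\vp}$. Thus $f_t\ge e^{-L}f_0$ on $[0,T]$, which forces
$\Lambda(f_0)<\infty$. Consequently (\ref{crit}) fails, for every solution and every $T>0$, when $f_0$ has
an atom. It also fails when $f_0$ is proportional to $|v|^{-k}{\bf 1}_{\{|v|\le1\}}$ with $3+\gamma\le k<3$,
although such a function has a finite entropy.

The equation is invariant under $f_t(v)\mapsto\lambda^{3+\gamma}f_t(\lambda v)$, so that the critical space is
$L^{3/(3+\gamma)}$. Theorem \ref{main} is therefore supercritical however small $|\gamma|$ is, while the
constant in (ii) does not depend on the data at all.

The value $1/8$ is not optimized. However, the two-particle inequality on which we rely is false for
$b\equiv1$ and $\gamma<-1/2$ (see the end of the appendix). The full range $\gamma\in(-2,0)$ remains open and
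requires another functional.

\section{Proof}\label{pro}

From now on, $(A1)$ and $(A2)$ are in force and $\gamma\in[-1/8,0)$. The constants $C$ depend only on $b$,
and the constants $C_T$ on $b$ and $T$. We denote by $M^\circ$ the symmetric traceless part of a matrix $M$,
so that $A_\vp=(D^2\vp)^\circ$. The space $\cI$ spanned by $1,v_1,v_2,v_3,|v|^2$ is annihilated by $\cC$ and
by $\vp\mapsto A_\vp$. For $\e>0$, we set
$$
\alpha_\e=(\e^2+|v-v_*|^2)^{\gamma/2},\qquad\cA_\e\vp=\alpha_\e\,\cC\vp,\qquad
\pr{Q_\e(\mu),\vp}=\frac12\iint\cA_\e\vp\,d\mu\,d\mu .
$$
The following two-particle inequality is the heart of the paper. Its proof closes the section.

\begin{prop}\label{pair}
(i) The operator $\cC$ is bounded from $C^2_b(\rr^3)$ to $C_b^2(\rr^6)$.

(ii) For $\vp\in C^2_b$ and $\e>0$, define
$$
K(v,v_*)=A_\vp(v)+\alpha_\e^{-1}\big(D^2_v\cA_\e\vp(v,v_*)\big)^\circ .
$$
There are $q\in(2,3]$ and $\gamma_0\in(0,1/8]$, depending only on $b$, such that for all
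$\gamma\in[-\gamma_0,0)$ and all $\vp,\e,v,v_*$,
\begin{equation}\label{key}
|K(v,v_*)|^q+|K(v_*,v)|^q\le2\int b(\theta)|A_\vp(v')|^qd\sigma .
\end{equation}
If $b\equiv1$, one may take $q=3$ and $\gamma_0=1/8$.
\end{prop}

We fix such $q$ and $\gamma_0$, and we assume that $\gamma\in[-\gamma_0,0)$. We also need an inequality of
Korn type (compare with Dain \cite{d}), which is checked in the appendix.

\begin{lem}\label{korn}
For every $\vp\in C^2(\rr^3)$ and every closed ball $B$ of radius $\rho$, there is $P\in\cI$ such that
$$
\rho^{-1/2}\sup_B|\vp-P|+[\vp-P]_{C^{1/2}(B)}\le C\|A_\vp\|_{L^2(B)} .
$$
\end{lem}

Fix an even, smooth, compactly supported probability density $\kappa$, positive on the closed unit ball, and
put $a_\vp=(|A_\vp|^2*\kappa)^{1/2}$. Then $\|A_\vp\|_{L^2(B(v,1))}\le Ca_\vp(v)$. If $r=|v-v_*|\le1$, Lemma
\ref{korn} on the ball $B(v_*,r)$ gives $|\cC\vp(v,v_*)|\le Cr^{1/2}a_\vp(v_*)$. Since
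$0\le r^\gamma-\alpha_\e\le r^\gamma\min(1,\e^2/r^2)$, we get, for all $v,v_*$ and all $\e\in(0,1]$,
\begin{equation}\label{loc}
|\cA\vp|+|\cA_\e\vp|+\e^{-1/4}|\cA\vp-\cA_\e\vp|\le C\big(\|\vp\|_\infty+a_\vp(v_*)\big).
\end{equation}
Lemma \ref{korn} on a unit ball also shows that for all $x,y$,
\begin{equation}\label{hol}
|\vp(x)-\vp(y)|\le C\min(1,|x-y|)^{1/2}\big(\|\vp\|_\infty+a_\vp(x)\big).
\end{equation}

\vip
For $\e\in(0,1]$ and $\eta\in[0,1/2]$, consider the regularized equation
\begin{equation}\label{reg}
\partial_t\mu_t=F(\mu_t),\qquad F(\mu)=Q_\e(\mu)+\eta(\mu*\kappa-\mu).
\end{equation}
The term in $\eta$ puts some mass around each point, which will allow us to use (\ref{loc}).
As $\alpha_\e$ is bounded, (\ref{reg}) is a differential equation with a polynomial vector field in the
Banach space of finite signed measures. It preserves the probability measures, and its flow $S_t$ is $C^1$
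for the total variation norm.

We fix $\psi\in C_b^2$. Given $T\ge0$ and a probability measure $\mu$, we set $\mu_t=S_t\mu$ and solve
\begin{equation}\label{adj}
\partial_t\vp_t+\cL_t\vp_t+\eta(\vp_t*\kappa-\vp_t)=0,\qquad\vp_T=\psi,
\end{equation}
where $\cL_t\vp(v)=\int\cA_\e\vp(v,v_*)\mu_t(dv_*)$. By Proposition \ref{pair}-(i), $\cL_t$ is a
norm-continuous family of bounded operators on $C^2_b$. Thus (\ref{adj}) has a unique solution in
$C^1([0,T],C_b^2)$, and its norm is bounded in terms of $b,\e,T,\|\psi\|_{C^2_b}$ only. We call
$\Psi(T,\mu)$ the function $\vp_0$. Since (\ref{adj}) is the adjoint of the linearization of (\ref{reg}),
we have for any probability measures $\nu_0,\nu_1$, with $\nu_z=(1-z)\nu_0+z\nu_1$,
\begin{equation}\label{dual}
\pr{S_T\nu_1-S_T\nu_0,\psi}=\int_0^1\pr{\nu_1-\nu_0,\Psi(T,\nu_z)}dz .
\end{equation}
We now derive bounds that do not depend on $\e$.

\begin{lem}\label{apriori}
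(i) If $\eta=0$, then $\cE_t=\pr{\mu_t,|A_{\vp_t}|^q}$ is nondecreasing on $[0,T]$.

(ii) If $\eta>0$ and $\|\psi\|_{C_b^2}\le1$, then for every probability measure $\mu$ and every $T'\le T$,
the function $\vp=\Psi(T',\mu)$ satisfies
$$
\pr{\mu,|A_\vp|^2}\le C_T,\qquad\|\vp\|_\infty\le C_T\eta^{-1/2}.
$$
\end{lem}

\begin{proof}
Write $A=A_{\vp_t}$, and let $K$ be associated with $\vp_t$. By (\ref{adj}),
$$
\partial_tA(v)=-\int\alpha_\e[K(v,v_*)-A(v)]\mu_t(dv_*)-\eta(A*\kappa-A)(v).
$$
Hence $\cE_t'=I_1+\eta I_2$, where
\begin{align*}
I_1&=\iint\alpha_\e\Big[\int b|A(v')|^qd\sigma-|A(v)|^q\\
&\hskip2cm-q|A(v)|^{q-2}A(v):\big(K(v,v_*)-A(v)\big)\Big]\mu_t(dv)\mu_t(dv_*),\\
I_2&=\pr{\mu_t,\ |A|^q*\kappa+(q-1)|A|^q-q|A|^{q-2}A:(A*\kappa)}.
\end{align*}
By convexity, the bracket in $I_1$ is at least $\int b|A(v')|^qd\sigma-|K(v,v_*)|^q$. Symmetrizing in
$(v,v_*)$ and using (\ref{key}), we find $I_1\ge0$. This proves (i).

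For (ii), it suffices to treat $T'=T$, as our constants are nondecreasing in $T$. The Young and Jensen
inequalities give
$$
q|A|^{q-1}|A*\kappa|\le\tfrac12|A|^q*\kappa+C|A|^q,\qquad a_{\vp_t}^q\le|A|^q*\kappa .
$$
So $\cE_t'\ge-C\cE_t+\frac\eta2\pr{\mu_t,a_{\vp_t}^q}$. As $\cE_T\le1$,
$$
\cE_0+\eta\int_0^T\pr{\mu_t,a^q_{\vp_t}}dt\le C_T .
$$
This yields the first bound, and also $\int_0^T\pr{\mu_t,a_{\vp_t}}dt\le C_T\eta^{-1/2}$. By (\ref{loc}),
$\|\cL_t\vp_t\|_\infty\le C\|\vp_t\|_\infty+C\pr{\mu_t,a_{\vp_t}}$. The second bound follows from (\ref{adj})
and the Gronwall Lemma.
\end{proof}

Next, every weak solution stays close to a solution of (\ref{reg}). For a probability measure $f$, we write
$f^\eta=(1-\eta)f+\eta f*\kappa$.

\begin{lem}\label{comp}
Let $f$ be a weak solution, $\eta\in(0,1/2]$, $\e=\eta^4$ and $\|\psi\|_{C_b^2}\le1$. Then
$$
|\pr{f_T-S_Tf_0^\eta,\psi}|\le C_T\eta^{1/2}.
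$$
\end{lem}

\begin{proof}
{\it Step 1.} We first check that $f^\eta_t$ almost solves (\ref{reg}). For $\vp\in C^2_b$, we have
$\frac d{dt}\pr{f_t^\eta,\vp}=\pr{F(f_t^\eta),\vp}+R_t(\vp)$ for a.e. $t$, where
\begin{align*}
R_t(\vp)={}&\pr{Q(f_t)-Q_\e(f_t),\vp}+\eta\pr{Q(f_t),\vp*\kappa-\vp}\\
&+\pr{Q_\e(f_t)-Q_\e(f_t^\eta),\vp}-\eta\pr{f_t^\eta,\vp*\kappa-\vp}.
\end{align*}
We claim that
\begin{equation}\label{resid}
|R_t(\vp)|\le C\eta\big(\|\vp\|_\infty+\pr{f_t,a_\vp}\big).
\end{equation}
The first two terms are handled by (\ref{loc}), $\e^{1/4}=\eta$ and $\|\vp*\kappa\|_{C^2_b}\le C\|\vp\|_\infty$.
The last one is at most $2\eta\|\vp\|_\infty$. For the third one, $f_t^\eta\otimes f_t^\eta-f_t\otimes f_t$ is
$\eta$ times a combination, with bounded coefficients, of $f_t\otimes f_t$ and of products having a factor
$f_t*\kappa$. We use (\ref{loc}) for the former and $\Lambda(f_t*\kappa)\le C$ for the latter.

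\vip
{\it Step 2.} Let $\delta=T/N$ and $t_k=k\delta$. Below, the constants hidden in $O(\cdot)$ may depend on
$b,\eta,T$, but on nothing else. We write
\begin{equation}\label{tele}
\pr{f_T^\eta-S_Tf_0^\eta,\psi}=\sum_{k=0}^{N-1}
\pr{S_{T-t_{k+1}}f^\eta_{t_{k+1}}-S_{T-t_{k+1}}S_\delta f^\eta_{t_k},\psi}.
\end{equation}
Fix $k$, and put $\nu_0=S_\delta f^\eta_{t_k}$ and $\nu_1=f^\eta_{t_{k+1}}$. By (\ref{dual}), the $k$-th term is
the average over $z\in[0,1]$ of $\pr{\nu_1-\nu_0,\vp}$, with $\vp=\Psi(T-t_{k+1},\nu_z)$. Recall that
$\|\vp\|_{C_b^2}=O(1)$.

For $t\in[t_k,t_{k+1}]$, let $\mu_t=S_{t-t_k}f^\eta_{t_k}$. Both $f_t^\eta$ and $\mu_t$ are at distance
$O(\delta)$ from $f^\eta_{t_k}$ in the dual of $C_b^2$. Moreover
$\pr{F(f_t^\eta)-F(\mu_t),\vp}=\pr{f_t^\eta-\mu_t,\phi}$, where
$$
\phi=\frac12\int\cA_\e\vp(\cdot,v_*)(f_t^\eta+\mu_t)(dv_*)+\eta(\vp*\kappa-\vp)
$$
satisfies $\|\phi\|_{C_b^2}=O(1)$. Therefore
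\begin{equation}\label{step}
\pr{\nu_1-\nu_0,\vp}=\int_{t_k}^{t_{k+1}}R_t(\vp)dt+O(\delta^2).
\end{equation}

\vip
{\it Step 3.} In total variation, $\nu_z$ is at distance $O(\delta)$ from
$$
(1-z)f^\eta_{t_k}+zf^\eta_{t_{k+1}}\ \ge\ \eta\big((1-z)f_{t_k}+zf_{t_{k+1}}\big)*\kappa .
$$
Lemma \ref{apriori}-(ii) thus gives
$\eta\pr{(1-z)f_{t_k}+zf_{t_{k+1}},a_\vp^2}\le C_T+O(\delta)$. The function $a_\vp^2=|A_\vp|^2*\kappa$ has norm
$O(1)$ in $C^2_b$, so that $\pr{f_t,a_\vp^2}\le C_T/\eta+O(\delta)$ for all $t\in[t_k,t_{k+1}]$. Since also
$\|\vp\|_\infty\le C_T\eta^{-1/2}$, we deduce from (\ref{resid}) that
$$
|R_t(\vp)|\le C_T\eta^{1/2}+O(\delta^{1/2}).
$$
We insert this in (\ref{step}) and (\ref{tele}), and we let $N\to\infty$. It remains to note that
$|\pr{f_T-f_T^\eta,\psi}|\le2\eta$.
\end{proof}

{\it Proof of Theorem \ref{main}.}

{\it Step 1: uniqueness and (ii).} Let $\|\psi\|_{C_b^2}\le1$, $\eta\in(0,1/2]$ and $\e=\eta^4$. We apply
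(\ref{dual}) with $\nu_0=f_0^\eta$ and $\nu_1=g_0^\eta$. Let $\vp=\Psi(T,\nu_z)$ with, say, $z\le1/2$; for
$z>1/2$, exchange the roles of $f_0$ and $g_0$. Then $\nu_z\ge\frac\eta2f_0*\kappa$, and Lemma
\ref{apriori}-(ii) gives
$$
\|\vp\|_\infty^2+\pr{f_0,a_\vp^2}\le C_T/\eta .
$$
Now $\pr{\nu_1-\nu_0,\vp}=\pr{g_0-f_0,(1-\eta)\vp+\eta\vp*\kappa}$, and $\vp*\kappa$ also admits the bound on
the right of (\ref{hol}). Coupling $f_0$ with $g_0$ and using the Cauchy-Schwarz inequality, we get
$|\pr{\nu_1-\nu_0,\vp}|\le C_T\eta^{-1/2}\cW(f_0,g_0)^{1/2}$. With Lemma \ref{comp}, this shows that
$$
|\pr{f_T-g_T,\psi}|\le C_T\big(\eta^{1/2}+\eta^{-1/2}\cW(f_0,g_0)^{1/2}\big).
$$
If $f_0=g_0$, we let $\eta\to0$ and find $f_T=g_T$. Otherwise, we choose $\eta=\cW(f_0,g_0)^{1/2}/2$.

\vip
{\it Step 2: existence.} Let $\mu^\e_t$ solve (\ref{reg}) with $\eta=0$ and $\mu_0^\e=f_0$. The function
$\phi_R(v)=|v|^2/(R^2+|v|^2)$ is a nondecreasing subadditive function of $|v|^2$. Hence
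$\cC\phi_R\le\phi_R(v)+\phi_R(v_*)$. We use this bound for $|v-v_*|\ge1$, and $\|D^2\phi_R\|_\infty\le CR^{-2}$
for $|v-v_*|\le1$. This gives
$$
\frac d{dt}\pr{\mu_t^\e,\phi_R}\le\pr{\mu^\e_t,\phi_R}+CR^{-2}.
$$
So the $\mu_t^\e$ are tight, locally uniformly in $t$. They are also Lipschitz in time in the dual of $C_b^2$,
uniformly in $\e$. For $\vp\in C_b^2$, $\cA_\e\vp$ tends uniformly to the bounded continuous function $\cA\vp$.
Thus $\mu^\e$ has limit points as $\e\to0$, and all of them are weak solutions. By Step 1, the whole family
converges.

\vip
{\it Step 3: point (iii).} We work with $\eta=0$ and $\|D^2\psi\|_\infty\le1$. Let
$G(v)=c_1(1+c_2|v|^2)^{-4}$ have mass $1$ and second moment $1$. Consider a probability measure
$\nu\ge\lambda G$, with $\lambda\in(0,1]$, and $\vp=\Psi(T,\nu)$. By Lemma \ref{apriori}-(i),
$\pr{\nu,|A_\vp|^2}\le1$ whatever $T$ is. So $\|A_\vp\|_{L^2(B(0,2^j))}\le C\lambda^{-1/2}2^{4j}$ for $j\ge0$.

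Let $P_j$ be given by Lemma \ref{korn} on $B(0,2^j)$. The polynomial $P_{j+1}-P_j$ has degree at most $2$ and is
bounded by $C\lambda^{-1/2}2^{9j/2}$ on this ball. For $k>j$, its $C^{1/2}$ seminorm on $B(0,2^k)$ is therefore at
most $C\lambda^{-1/2}2^{5j/2}2^{3k/2}$. Summing over $j<k$, we see that $\phi=\vp-P_0$ satisfies
$$
|\phi(x)-\phi(y)|\le C\lambda^{-1/2}|x-y|^{1/2}(1+|x|+|y|)^4,\qquad x,y\in\rr^3 .
$$
The measures $f_0,g_0,G$ give the same integral to $P_0$, and $G$ has a moment of order $9/2$. Using H\"older's
inequality for the second bound, we find
\begin{align*}
|\pr{f_0-G,\vp}|+|\pr{g_0-G,\vp}|&\le C(1+m_6)\lambda^{-1/2},\\
|\pr{f_0-g_0,\vp}|&\le C(1+m_6)\lambda^{-1/2}W_2(f_0,g_0)^{1/2}.
\end{align*}
We apply (\ref{dual}) along the three segments joining successively $f_0$, $(1-\lambda)f_0+\lambda G$,
$(1-\lambda)g_0+\lambda G$ and $g_0$. On the first one, $\nu_z\ge z\lambda G$ and $\nu_1-\nu_0=\lambda(G-f_0)$,
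and the last one is similar. We obtain
$$
|\pr{S_Tf_0-S_Tg_0,\psi}|\le C(1+m_6)\big(\lambda^{1/2}+\lambda^{-1/2}W_2(f_0,g_0)^{1/2}\big).
$$
We choose $\lambda=(W_2(f_0,g_0)/2)^{1/2}\le1$ and let $\e\to0$, using Step 2. \qed

\vip
It remains to prove the two-particle inequality. For a function $h$ on $\rr^3$, scalar or not, let
$$
\cB h(x)=\int b(\theta)h(|x|\sigma)d\sigma,
$$
where $\theta$ is the angle between $x$ and $\sigma$. This operator commutes with rotations and dilations. It acts
as a multiplier on spherical harmonics, so it preserves polynomials and commutes with $\Delta$. We put $n=e_3$, and
we use the spherical coordinates $(\theta,\omega)$ of $\sigma$ with pole $n$, the frame
$(\sigma,e_\theta,e_\omega)$, and the shorthand $c=\cos\theta$, $s=\sin\theta$. The next lemma is proved in the
appendix. Point (a) is essentially the formula used by Villani \cite{v2} for the Fisher information.

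\begin{lem}\label{sph}
Let $h$ be a polynomial and let $J=cI+\sigma n^T-n\sigma^T$.

(a) We have $\nabla\cB h(n)=\int b\,J^T\nabla h(\sigma)d\sigma$, and $J^TJ=I-s^2e_\omega e_\omega^T$.

(b) For each symmetric traceless matrix $E$, there is a field $M_E(\sigma)$ of symmetric traceless matrices, not
depending on $h$, such that
$$
E:D^2\cB h(n)=\int b\,M_E:A_h\,d\sigma,\qquad|M_E|\le|E|,\qquad\sigma^TM_E\sigma=n^TEn .
$$

(c) For each $q>2$, there is $P\in\cI$ such that
$$
\sup_{S^2}\big(|h-P|+|\nabla(h-P)|\big)\le C_q\|A_h\|_{L^q(d\sigma)} .
$$
\end{lem}

{\it Proof of Proposition \ref{pair}.}

{\it Step 1.} Write $v=y+x$, $v_*=y-x$ and $\Phi(y,x)=\vp(y+x)+\vp(y-x)$. Then $\cC\vp=\cB\Phi-\Phi$, where $\cB$
acts on $x$. Suppose that $\vp$ is a polynomial. By Lemma \ref{sph}-(a),(b) and $\Delta\cB=\cB\Delta$, each
derivative of $\cB\Phi$ of order at most $2$ at $(y,x)$ is controlled by the derivatives of $\Phi$ of the same order
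on $\{y\}\times\{|x'|=|x|\}$. Polynomials being dense in $C^2$ on balls, (i) follows.

For the same reason, it suffices to prove (\ref{key}) for a polynomial $\vp$ and, by continuity, for $v\ne v_*$. After
a translation, a rotation and a dilation (which changes $\e$), we may take $v=n$ and $v_*=-n$, so that $v'=\sigma$.

\vip
{\it Step 2.} We split $\vp=\vp^e+\vp^o$ into its even and odd parts, and $A=A_\vp=A^e+A^o$ accordingly. We have
$\nabla_v=\frac12(\nabla_y+\nabla_x)$ and $\nabla_{v_*}=\frac12(\nabla_y-\nabla_x)$. At $y=0$,
$$
\Phi=2\vp^e,\qquad\nabla_y\Phi=2\nabla\vp^o,\qquad D_y^2\Phi=2D^2\vp^e .
$$
With $\tau=4/(4+\e^2)\in(0,1)$, $\gamma_1=\gamma\tau$ and $\gamma_2=\gamma(\gamma-2)\tau^2$, we also have
$$
\nabla_v\alpha_\e=-\nabla_{v_*}\alpha_\e=\frac{\gamma_1}2\alpha_\e n,\qquad
(D_v^2\alpha_\e)^\circ=(D_{v_*}^2\alpha_\e)^\circ=\frac{\gamma_2}4\alpha_\e(nn^T)^\circ .
$$
The Leibniz rule gives $K(v,v_*)=K^e+K^o$ and $K(v_*,v)=K^e-K^o$, where, all functions being evaluated at $n$,
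\begin{align}
K^e&=K_0^e+\gamma_1\big(n\otimes\nabla(\cB-1)\vp^e\big)^\circ
+\frac{\gamma_2}2\,(\cB-1)\vp^e\,(nn^T)^\circ,\label{ke}\\
K^o&=K_0^o+\gamma_1\big(n\otimes(\cB-1)\nabla\vp^o\big)^\circ,\label{ko}\\
K_0^e&=\frac12\big[\cB A^e+(D^2\cB\vp^e)^\circ\big],\qquad K_0^o=(\nabla\cB\nabla\vp^o)^\circ .\nonumber
\end{align}

\vip
{\it Step 3.} We show that there is $\beta<1$, depending only on $b$, such that
\begin{equation}\label{gap}
|K_0^e|\le\beta\|A^e\|_{L^2(bd\sigma)},\qquad|K_0^o|\le\beta\|A^o\|_{L^2(bd\sigma)} .
\end{equation}
Let $E\ne0$ be symmetric and traceless. By Lemma \ref{sph}, and since $JE$ is traceless,
$$
E:K_0^e=\int b\,\frac{E+M_E}2:A^ed\sigma,\qquad E:K_0^o=\int b\,(JE):A^od\sigma .
$$
Both kernels have norm at most $|E|$ at each point. If the first one had norm $|E|$ a.e., we would have $M_E=E$ a.e.
Then $\sigma^TE\sigma$ would be constant, whence $E=0$. For the second one, $|JE|^2=|E|^2-s^2|Ee_\omega|^2$, and a
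nonzero symmetric traceless matrix cannot vanish on the plane $n^\perp$. So the two linear forms have norm strictly
less than $|E|$ for the $L^2(bd\sigma)$ norm of $A^e$ and $A^o$. These norms are seminorms in $E$, which lives in a
space of dimension $5$, and (\ref{gap}) follows by compactness.

\vip
{\it Step 4.} Choose $q\in(2,3]$ such that $\sqrt2\beta<2^{1/q}$. The terms containing $\gamma_1$ or $\gamma_2$ in
(\ref{ke}) and (\ref{ko}) vanish for $\vp\in\cI$. By Lemma \ref{sph}-(a), they are bounded by
$C|\gamma|\sup_{S^2}(|\vp|+|\nabla\vp|)$. By Lemma \ref{sph}-(c), and since $b\ge b(\pi/2)>0$, they are thus bounded
by $C|\gamma|\|A\|_{L^q(bd\sigma)}$. As $b$ is symmetric, $A^e$ and $A^o$ are orthogonal in $L^2(bd\sigma)$. Hence
\begin{align*}
\big(|K^e+K^o|^q+|K^e-K^o|^q\big)^{1/q}&\le\sqrt2\big(|K^e|^2+|K^o|^2\big)^{1/2}\\
&\le\big(\sqrt2\beta+C|\gamma|\big)\|A\|_{L^q(bd\sigma)} .
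\end{align*}
This gives (\ref{key}) when $|\gamma|$ is small enough. The explicit values for $b\equiv1$ are obtained in the
appendix. \qed

\section{Appendix}\label{app}

{\it Proof of Lemma \ref{korn}.} By scaling, we may suppose that $B$ is the unit ball. The inequality of Ne\v cas
\cite{ne} states that $\|p-\bar p\|_{L^2(B)}\le C\|\nabla p\|_{H^{-1}(B)}$ for $p\in L^2(B)$ with mean value $\bar p$.
We apply it to $p=\Delta\vp$, for which $\nabla p=\frac32{\rm div}A_\vp$. This gives
$\|D^2(\vp-\bar p|v|^2/6)\|_{L^2(B)}\le C\|A_\vp\|_{L^2(B)}$. We conclude with the Poincar\'e inequality and the
embedding $H^2(B)\subset C^{1/2}(B)$. \qed

\vip
We now describe the traceless Hessian of a polynomial $h$ on the unit sphere. Let $\partial_\rho$ be the radial
derivative, let $\nabla_S$ and $\Delta_S$ be the spherical gradient and Laplacian, and put $\chi=\partial_\rho h-h$.
Let $X=\frac32\sigma^TA_h\sigma$, let $Y$ be the tangential part of $A_h\sigma$, and let $Z$ be the traceless part of
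the restriction of $A_h$ to the tangent plane. Then
\begin{gather*}
X=\partial_\rho^2h-\partial_\rho h-\tfrac12\Delta_Sh,\qquad Y=\nabla_S\chi,\\
Z_{\theta\theta}=\tfrac12\big(\partial_\theta^2h-\tfrac cs\partial_\theta h-s^{-2}\partial_\omega^2h\big),\qquad
Z_{\theta\omega}=\partial_\theta(s^{-1}\partial_\omega h),\\
|A_h|^2=\tfrac23X^2+2|Y|^2+2Z_{\theta\theta}^2+2Z_{\theta\omega}^2 .
\end{gather*}
Below, integrals without a specified measure are taken against $d\sigma$. For $e\in\rr^3$, we have
\begin{gather}
\chi(n)-\int\chi=-\int\frac{1+c}sY_\theta,\qquad
h(n)-\int(1+3c)h=\int(1+c)Z_{\theta\theta},\label{i1}\\
\partial_1h(n)-3\int\sigma_1h=\int\frac{2+3c-c^3}s\sin\omega\,Z_{\theta\omega},\label{i2}\\
\int\nabla h\cdot e=\int\big[\tfrac12Y\cdot e+3(\sigma\cdot e)h\big],\qquad
\int\sigma^TD^2h\,e=\int\big[(\sigma\cdot e)X+\tfrac32Y\cdot e\big].\label{i3}
\end{gather}
Indeed, in (\ref{i1}) only the average over $\omega$ matters. For functions of $c$, we have
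$Y_\theta=-s\partial_c\chi$, $Z_{\theta\theta}=\frac12s^2\partial_c^2h$ and $d\sigma=dc/2$, and we integrate by parts.
In (\ref{i2}), only the Fourier mode $h=s\,k(\theta)\cos\omega$ matters. Then $Z_{\theta\omega}=-k'\sin\omega$, and
both sides equal $k(0)-\frac34\int_0^\pi s^3k\,d\theta$. Finally, (\ref{i3}) follows from
$\Delta_S(\sigma\cdot e)=-2\sigma\cdot e$. This identity gives $\int Y\cdot e=2\int(\sigma\cdot e)\chi$ and
$\int\nabla h\cdot e=\int(\sigma\cdot e)(\chi+3h)$, and also $\int(\sigma\cdot e)(\partial_\rho^2h-X)=\int(\sigma\cdot e)\chi$.

The space of symmetric traceless matrices is the orthogonal sum of three subspaces, generated under the rotations
around $n$ by
$$
E_0=\tfrac32nn^T-\tfrac12I,\qquad E_1=ne_1^T+e_1n^T,\qquad E_2=e_1e_1^T-e_2e_2^T .
$$

\vip
{\it Proof of Lemma \ref{sph}.} (a) The operator $\cB$ commutes with $\partial_\rho$, and $Jn=\sigma$. For $w\perp n$,
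it commutes with the derivative along the rotation field $x\mapsto(n\times w)\times x$. This field equals $w$ at $n$ and
$Jw$ at $\sigma$, whence the formula. Moreover $J$ is a rotation in the plane of $n$ and $\sigma$, and
$Je_\omega=ce_\omega$.

\vip
(b) We treat $E_0,E_1,E_2$ separately. The three resulting kernels are pointwise orthogonal, so the general case follows by
rotating around $n$ and adding.

Since $\cB$ commutes with $\partial_\rho$ and $\Delta_S$, we have $E_0:D^2\cB h(n)=\int bX$. We take
$M_{E_0}=\frac32\sigma\sigma^T-\frac12I$. As in (a), $E_1:D^2\cB h(n)=2\int b\,Y\cdot Je_1$. We take
$M_{E_1}=\sigma(Je_1)^T+(Je_1)\sigma^T$, and we note that $Je_1\perp\sigma$ and $|Je_1|\le1$.

For $E_2$, let $D_i=x_3\partial_i-x_i\partial_3$. Then $E_2:D^2\cB h(n)=\int b\,(D_1^2-D_2^2)h$, and only the mode
$h=u(\theta)\cos2\omega$ contributes. Since $D_1-iD_2=e^{-i\omega}(\partial_\theta-i\frac cs\partial_\omega)$, the average
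over $\omega$ of $(D_1^2-D_2^2)h$ is $\frac12(u''+3\frac csu'-2u)$. For this mode,
$Z_{\theta\theta}=\frac12Z_1\cos2\omega$ and $Z_{\theta\omega}=-\frac12Z_2\sin2\omega$, where
$$
Z_1=u''-\frac csu'+\frac4{s^2}u,\qquad Z_2=4\Big(\frac us\Big)'
$$
are bounded. A direct computation shows that
$$
u''+3\frac csu'-2u=Z_1+cZ_2-6u,\qquad6u=2s^2Z_1-\frac{s^2}2(sZ_2)' .
$$
By $(A2)$, $b$ is locally Lipschitz and $b'=-\ell\,b\,c/s$, with $\ell(\theta)\in[0,4]$ a.e. Also, $bs^2\to0$ at both poles,
by monotonicity and integrability. An integration by parts gives
$$
\int_0^\pi b\,s\Big(u''+3\frac csu'-2u\Big)d\theta=\int_0^\pi b\,s\,(m_1Z_1+m_2Z_2)d\theta,
$$
with $m_1=1-2s^2$ and $m_2=c(1+\frac{\ell-3}2s^2)$. We have $|m_1|\le1$ and $|m_2|\le1$, because
$(1-s^2)(1+s^2/2)^2\le1$. So we may take
$$
M_{E_2}=m_1\cos2\omega\,(e_\theta e_\theta^T-e_\omega e_\omega^T)
-m_2\sin2\omega\,(e_\theta e_\omega^T+e_\omega e_\theta^T).
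$$

(c) Subtracting an element of $\cI$, we may suppose that $\int h=\int\chi=0$ and $\int\sigma h=0$. The formulas (\ref{i1}) and
(\ref{i2}) hold for any choice of the pole and of the tangent direction. They express $h$, $\partial_\rho h$ and $\nabla_Sh$ at
this pole as integrals of $A_h$ against kernels bounded by $C/s$. Since $q>2$, the function $1/s$ belongs to
$L^{q/(q-1)}(d\sigma)$. \qed

\vip
{\it Proof of (\ref{key}) for $b\equiv1$, $q=3$ and $\gamma\in[-1/8,0)$.} Here $\cB h$ is the spherical mean of $h$. We set
$$
p=-\gamma_1\in[0,\tau/8],\qquad\zeta=-\gamma_1-\gamma_2/2=|\gamma|\tau(1-\tau)-\gamma^2\tau^2/2 ,
$$
so that $\zeta\le\tau(1-\tau)/8$ and $|\zeta|\le1/32$. Let ${\bf m}[\cdot]$ be the mean for the probability measure
$I_0^{-1}s^{1/3}d\sigma$, where
$$
I_0=\int s^{1/3}d\sigma=\frac{\sqrt\pi\,\Gamma(7/6)}{2\,\Gamma(5/3)}=0.9107\dots
$$
The relation $(k+3)\int s^{k+2}=(k+2)\int s^k$ gives ${\bf m}[s^2]=0.7$ and ${\bf m}[s^{-2}]=4$.

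We will write $E:K^e$ and $E:K^o$ in the form
$$
\int M:A=\int\big[m_XX+m_Y\cdot Y+m_\theta Z_{\theta\theta}+m_\omega Z_{\theta\omega}\big],
$$
with $A=A^e$ or $A^o$, and with $|M|^2=\frac32m_X^2+\frac12(|m_Y|^2+m_\theta^2+m_\omega^2)$. By the Cauchy-Schwarz inequality,
$$
\Big(\int M:A\Big)^2\le I_0\,{\bf m}[|M|^2]\int s^{-1/3}|A|^2 .
$$
The squared norm of each of the two linear forms, relative to $\int s^{-1/3}|A|^2$, is a quadratic form in $E$, invariant under
the rotations around $n$. The three subspaces above are inequivalent irreducible representations of this group. So it suffices to
estimate $\varrho={\bf m}[|M|^2]/|E|^2$ for $E=E_0,E_1,E_2$. Recall that $|E_0|^2=3/2$ and $|E_1|^2=2$.

\vip
{\it Even part.} We use (\ref{ke}), (\ref{i1}) and (\ref{i2}), discarding the terms that vanish by parity. Since
$E_0:A=(1-\frac32s^2)X-3csY_\theta+\frac32s^2Z_{\theta\theta}$,
$$
E_0:K^e=\int\Big[\Big(1-\frac34s^2\Big)X-\Big(\frac32cs+p\frac cs\Big)Y_\theta
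+\Big(\frac34s^2+\zeta\Big)Z_{\theta\theta}\Big].
$$
For $E_0$, we thus have
\begin{align*}
\varrho&={\bf m}\Big[1-\frac34s^2+pc^2+\frac{p^2c^2}{3s^2}+\frac{\zeta s^2}2+\frac{\zeta^2}3\Big]
=0.475+0.3p+p^2+0.35\zeta+\frac{\zeta^2}3\\
&\le0.475+0.08125\,\tau-0.028125\,\tau^2+\frac1{3072}\le0.5285 .
\end{align*}
Next, $E_1:K^e=\frac12\int E_1:A^e+2p\int s^{-1}\sin\omega\,Z_{\theta\omega}$, so that $\varrho\le(\frac12+\sqrt2p)^2\le0.46$ for
$E_1$. Finally $E_2:K^e=\frac12\int E_2:A^e$, so that $\varrho=1/4$ for $E_2$.

\vip
{\it Odd part.} With $e=En$, (\ref{ko}) and (\ref{i3}) give
$$
E:K^o=\int\Big[(\sigma\cdot e)X+\frac{3-p}2Y\cdot e\Big]
+p\Big(\nabla\vp^o(n)\cdot e-3\int(\sigma\cdot e)\vp^o\Big).
$$
This vanishes for $E_2$. For $E_0$, we have $e=n$, and (\ref{i1}) yields
\begin{equation}\label{odd}
E_0:K^o=\int\Big[cX-\Big(\frac32s+\frac ps-\frac{ps}2\Big)Y_\theta+pcZ_{\theta\theta}\Big].
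\end{equation}
In this case,
\begin{align*}
\varrho&={\bf m}\Big[1-\frac{s^2}4+p\Big(1-\frac{s^2}2\Big)+\frac{p^2}3\Big(\frac1{s^2}-\frac34s^2\Big)\Big]\\
&=0.825+0.65p+\frac{3.475}3p^2\le0.9244 .
\end{align*}
For $E_1$, we have $e=e_1$, and (\ref{i2}) gives $m_\omega=p(3c-c^3)s^{-1}\sin\omega$. Since $|3c-c^3|\le2$,
$$
\varrho\le\frac12{\bf m}\Big[\frac32\sigma_1^2+\frac98(1-\sigma_1^2)+\frac{p^2}{s^2}\Big]\le0.66 .
$$

\vip
{\it Conclusion.} Normalize $\|A_\vp\|_{L^3(d\sigma)}=1$. By parity and H\"older's inequality,
$$
\int s^{-1/3}\big(|A^e|^2+|A^o|^2\big)=\int s^{-1/3}|A_\vp|^2\le\Big(\int s^{-1}\Big)^{1/3}=(\pi/2)^{1/3}.
$$
As $I_0(\pi/2)^{1/3}=1.0586\ldots<1.059$, the previous bounds imply that
$$
\frac{|K^e|^2}{0.56}+\frac{|K^o|^2}{0.98}\le1 .
$$
Let $U$ be the larger and $V$ the smaller of $|K^e|^2$ and $|K^o|^2$. Then $V/0.56+U/0.98\le1$, that is,
$V\le0.56-\frac47U$. By convexity, $|K^e+K^o|^3+|K^e-K^o|^3$ is largest when $K^e$ and $K^o$ are collinear. Hence it is at most
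$$
2\sqrt U\,(U+3V)\le2\sqrt U\Big(1.68-\frac57U\Big)\le2\times1.12\times\sqrt{0.784}<2 .
$$
This is (\ref{key}). \qed

\vip
We end with the limitation announced in Section \ref{res}. Take $b\equiv1$ and $\vp(v)=|v|^2v_3$ near the unit ball. Then
$K^e=0$, $X=4c$, $Y_\theta=-2s$ and $Z=0$. Formula (\ref{odd}), which is valid for every $\gamma<0$, gives
$K^o=\frac{10+4p}{12}A_\vp(n)$, whereas $|A_\vp(\sigma)|\le|A_\vp(n)|$ on the sphere. So when $\gamma<-1/2$ and $\e$ is small,
(\ref{key}) fails for every $q$.

\end{document}
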